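\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\cG}{\mathcal G}
\newcommand{\tO}{\widetilde O}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Runaway threshold for a driven particle in an infinite interacting gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A point body is pulled by a constant force through an infinite gas of interacting Newtonian particles in dimension $d\ge3$. The gas starts in equilibrium, and the potential between the body and a gas particle is bounded or diverges as $|x|^{-\alpha}$. We show that, if the Gibbs state is unique, the motion of the body is asymptotically that of free acceleration with positive probability exactly when the potential is bounded or $\alpha<d-1$. In this regime Ohm's law fails, however weak the force. For $d=3$ this is the threshold $\alpha=2$ conjectured by Butt\`a, Caglioti and Marchioro. The proof shows that a fast body outruns its own wake, and then averages the force exerted by the undisturbed gas.
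\end{abstract}

\section{Introduction}

A basic task of nonequilibrium statistical mechanics is to derive friction from Newton's equations. One would like to know when a medium can hold a driven body to a finite speed. The question arises in several settings.

(a) \emph{Ohm's law.} A charge in a weak field should acquire a drift proportional to the field. This is known for the periodic Lorentz gas in which a thermostat removes the excess energy \cite{CELS}.

(b) \emph{Viscous friction.} When the medium is a Vlasov fluid, the drag on a moving body can often be computed. We refer to the monograph \cite{BCM15}, and to \cite{HW} for the stopping power of a plasma.

(c) \emph{Runaway electrons.} In a plasma the drag decreases at high speeds, so fast electrons accelerate indefinitely \cite{Dr}. See \cite{HHJW} for rigorous results at the kinetic level.

All these works simplify the medium. Butt\`a, Caglioti and Marchioro studied the fully Hamiltonian model, where the medium consists of infinitely many interacting particles. For a bounded interaction between the body and the medium, they proved runaway for a gas confined to a tube and a large force \cite{BCM03}, and for a gas on the line and any force \cite{BCM04}. For an interaction with singularity $|x|^{-\alpha}$ in three dimensions, they conjectured in \cite{BCM03} that $\alpha=2$ is the threshold for runaway. The conjecture is supported by a theorem for a Vlasov fluid with one-dimensional symmetry that does not feel the body \cite{BMM}, and by a heuristic analysis of a free Vlasov fluid \cite{BFM}. As explained in \cite{BFM}, the obstacle in the particle model is the lack of good long time estimates on infinite dynamics beyond one dimension. To our knowledge, runaway in an interacting gas that fills $\R^3$ has not been proved even for bounded interactions.

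In this paper we establish the conjectured threshold for a gas that fills the whole space. The reason for it is as follows. While the body accelerates almost freely, at speed $v$ it has given the gas an energy much smaller than $v^2$. By Liouville's theorem the disturbed gas is then much slower than the body, so the body always enters gas that is still in equilibrium. The force exerted by such gas is a gradient, and it averages to zero. What remains are the hard collisions, whose impact parameters are of order $v^{-2/\alpha}$. They occur at the rate $v^{1-2(d-1)/\alpha}$. Since $v$ grows linearly, this rate is integrable in time exactly when $\alpha<d-1$.

We now define the model. Let $d\ge3$, let $\be$ be the first basis vector of $\R^d$, and let $M,E>0$. The body $(X,V)$ and the gas particles $(x_i,p_i)$ obey
\begin{equation}\label{eq:system}
\begin{cases}
\dot X=V,\qquad M\dot V=E\be-\sum_i\nabla\Psi(X-x_i),\\[2pt]
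\dot x_i=p_i,\qquad \dot p_i=-\sum_{j\ne i}\nabla\Phi(x_i-x_j)+\nabla\Psi(X-x_i).
\end{cases}
\end{equation}
Both potentials vanish outside the unit ball. We assume that $\Phi\in C^2(\R^d)$ is even and nonnegative, with $\Phi(0)>0$. The potential $\Psi$ is either \emph{bounded}, meaning that $\Psi\in C^2(\R^d)$, or \emph{singular}, meaning that $\Psi\in C^2(\R^d\setminus\{0\})$ and $\Psi(x)=g|x|^{-\alpha}$ near the origin, with $g,\alpha>0$.

Let $\mu$ be a Gibbs measure for $\Phi$ with activity $z$ and inverse temperature $\beta$, on locally finite configurations $\omega=\{(x_i,p_i)\}$. Put $U=\sum_i\Psi(X-x_i)$. For $u\ge0$, the initial state has the distribution
\[
\Prob_u(dX\,dV\,d\omega)=\mathrm{const}\cdot\mathbf 1_{[0,1]^d}(X)\,e^{-\beta M|V-u\be|^2/2-\beta U}\,dX\,dV\,\mu(d\omega).
\]
Thus under $\Prob_0$ the body starts in thermal equilibrium with the gas, and under $\Prob_u$ it is given an additional velocity $u\be$. The dynamics is well defined almost surely (Proposition~\ref{prop:dynamics}). We say that the body \emph{runs away} if $V_t/t\to(E/M)\be$ as $t\to\infty$.

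\begin{theorem}\label{thm:main}
Let $E>0$ be arbitrary.

\textup{(a)} Suppose that $\Psi$ is bounded, or singular with $\alpha<d-1$, and that $\mu$ is the only Gibbs measure with parameters $z,\beta$. Then there is $c>0$ such that
\[
\Prob_u(\text{the body runs away})\ge1-u^{-c}\quad\text{for all large }u.
\]
Moreover, the body runs away with positive $\Prob_0$-probability, and
\[
\liminf_{t\to\infty}t^{-2}\,\E_0(X_t\cdot\be)>0.
\]

\textup{(b)} Suppose that $\Psi$ is singular with $\alpha\ge d-1$, and let $\mu$ be any Gibbs measure. Then there is $c>0$ such that, for every $u\ge0$,
\[
\limsup_{t\to\infty}\Big|\frac{V_t}t-\frac EM\be\Big|\ge c\qquad\Prob_u\text{-almost surely}.
\]
\end{theorem}

In case (a) the mean drift velocity is infinite for every $E>0$, so Ohm's law fails. The Gibbs measure is unique, for instance, if $z\int(1-e^{-\beta\Phi})\,dx<1$ (see \cite{HZ,BGP}), and hence at any activity if the temperature is high. No scaling limit is taken, and no rate of decay of correlations is assumed. Two questions are left open. We do not prove that runaway is almost sure in case (a), nor that the body has a finite limiting velocity in case (b).

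Several of our tools have earlier sources. The construction of infinite dynamics from an invariant Gibbs measure goes back to Lanford \cite{La} and to Marchioro, Pellegrinotti and Presutti \cite{MPP}, and smooth cutoffs that preserve Gibbs measures were used by Fritz \cite{Fr}. Lemma~\ref{lem:cone} is a propagation bound of the kind proved for lattices in \cite{MPPT,BCDM}. Predicting the force from a slightly earlier state of a stopped trajectory is a device of Kesten and Papanicolaou \cite{KP}. For a free gas in the mean field limit, Bodineau and Le Bris \cite{BL} also obtain independence from the stability of the trajectory under a change of the environment. The main new step here is Proposition~\ref{prop:fresh}, which gives such independence in an interacting gas for all times.

\medskip
\textbf{Plan of the paper.} In Section~\ref{sec:dyn} we construct the dynamics and bound the wake in terms of the work done by the body. Section~\ref{sec:exp} describes the motion of a fast body over short times. In Section~\ref{sec:fresh} we prove that, given the history of a fast body, the gas ahead of it is Gibbsian up to a very small error. Section~\ref{sec:weak} uses this to average the force when $\alpha<d-1$, and Section~\ref{sec:strong} uses it to produce hard collisions when $\alpha\ge d-1$. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}.

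\section{Dynamics and a priori bounds}\label{sec:dyn}

We write $A=E/M$ and $x^1=x\cdot\be$. In the singular case let $r_t=\min(1,\min_i|X_t-x_i(t)|)$. In the bounded case we set $r_t\equiv1$ and $\alpha=0$. The work done by the body on the gas is
\[
W_t=H(X_0,V_0)-H(X_t,V_t),\qquad H(X,V)=\tfrac12M|V|^2-EX^1.
\]
The \emph{unperturbed motion} $\omega_t=\{(\bar x_i(t),\bar p_i(t))\}$ is the evolution of the same initial configuration $\omega$ with the body removed.

For bounded $\Lambda\subset\R^d$, let $\mu_\Lambda(\cdot|\xi)$ be the Gibbs kernel, which keeps the configuration $\xi$ outside $\Lambda$ and resamples it inside. Since $\Phi\ge0$, its partition function is at most $e^{z|\Lambda|}$ and its $k$-point correlation functions in $\Lambda$ are at most $z^k$. The momenta are independent and Maxwellian. In particular, the number $N_B$ of particles in a set $B$ satisfies
\begin{equation}\label{eq:poisson}
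\mu(N_B\ge k)\le(z|B|)^k/k!.
\end{equation}
If $B$ is a small enough cube, the bound on $\mu(N_B=k)$ gains a factor $e^{-\beta\Phi(0)k(k-1)/4}$. By H\"older's inequality, for each $R$ there is thus $\lambda>0$ such that $\int e^{\lambda N_B^2}d\mu$ is bounded uniformly over balls $B$ of radius $R$.

Let $\Prob_u^*$ be the product probability measure obtained by omitting $e^{-\beta U}$ from $\Prob_u$. Since $\Psi$ is bounded below, all moments of $d\Prob_u/d\Prob^*_u$ are bounded uniformly in $u$. Hence
\begin{equation}\label{eq:transfer}
\Prob_u(\omega\in\mathcal B)\le C\mu(\mathcal B)^{1/2}.
\end{equation}

A configuration is \emph{$w$-bounded at $x$} if the closed unit ball around $x$ contains at most $w$ particles, all with speed at most $w$. A solution is \emph{tame} if, on each bounded time interval, $r_t$ is bounded away from zero and the gas is $C\log(2+|x|)$-bounded at every $x$, for some $C$.

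\begin{proposition}\label{prop:dynamics}
Almost surely, \eqref{eq:system} has a unique tame solution for $t\ge0$, and the unperturbed equations have one for $t\in\R$. The unperturbed flow preserves $\mu$. Given $\e_0\in(0,1)$, there are $\delta_0,c>0$ such that, for all large $w$ and all $u\ge0$, each of the following holds with $\Prob_u$-probability at least $1-e^{-cw^2}$.

\textup{(a)} At each time $s<e^w$ such that $|V|<3w$ and $W<\delta_0w^2$ on $[0,s]$, the gas is $(w/100)$-bounded at all $|x|\le e^w$, and $U_s\le\e_0w^2$.

\textup{(b)} For $|s|<e^w$, the configuration $\omega_s$ is $w$-bounded at all $|x|\le e^w$.

\noindent In addition,
\begin{align}
\Prob_0\big(\sup_{s\le T}|V_s|>R\big)&\le Ce^{-cR^2}\quad\text{for }R\ge C(1+T),\label{eq:Vtail}\\
\Prob_0\big(X^1_t<-a,\ |X_t|<R\big)&\le CR^de^{-\beta Ea}.\label{eq:Xtail}
\end{align}
\end{proposition}

We first explain how to compare two motions, primed and unprimed, some of whose labels are shared. Suppose that the pair accelerations have range one, and that they and their Lipschitz constants are bounded by $G_0$. Given a Lipschitz function $\lambda(s)\ge1$, put
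\[
d_i=\min\big(1,\ |x_i-x_i'|+|p_i-p_i'|/\lambda\big),
\]
with $d_i=1$ if the label $i$ is not shared. A \emph{position of $i$} is either $x_i$ or $x_i'$. Suppose that $d_i<1$ and that both motions are $w$-bounded at the positions of $i$. At most $2w$ particles $j$ interact with $i$ in one of the motions, and each changes the acceleration by at most $2G_0(d_i+d_j)$. So, for almost every such time,
\begin{equation}\label{eq:local}
\dot d_i\le\Big(\lambda+\frac{|\dot\lambda|}\lambda\Big)d_i+\frac{8G_0w}\lambda\max_jd_j+\frac{|f_i-f_i'|}\lambda.
\end{equation}
Here $f_i,f_i'$ are any additional accelerations, and the maximum is over $i$ and these $j$. Each such $j$ has a position within distance $2$ of both positions of $i$. Also, $\dot d_i=0$ almost everywhere on $\{d_i=1\}$.

\begin{lemma}\label{lem:cone}
Let $\varphi(x,s)$ be Lipschitz, with constant $1$ in $x$ and with $\partial_s\varphi\le-c_0$, and let $\{\varphi(\cdot,0)>-1\}$ be bounded. Suppose that only finitely many particles visit this set, and that the two motions initially coincide on $\{\varphi(\cdot,0)>0\}$. Suppose also that, wherever $\varphi>-1$, both are Newtonian and $w$-bounded, with $f_i=f_i'$. If $\lambda$ is constant, $2w\le c_0$, and
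$\kappa c_0/2\ge\lambda+8G_0we^{2\kappa}/\lambda$,
then $d_i(s)\le e^{-\kappa\varphi(x,s)}$ for each position $x$ of $i$ at time $s$.
\end{lemma}

\begin{proof}
Let $\mathsf M(s)$ be the maximum of $1$ and of all the numbers $d_ie^{\kappa\varphi(x,s)}$. It is Lipschitz, and $\mathsf M(0)=1$. If $\mathsf M>1$, then at a maximizer $\varphi>0$, and $d_j\le e^{2\kappa}d_i$ in \eqref{eq:local}. Along the motion of this particle, $\varphi$ decreases at rate at least $c_0-w\ge c_0/2$. Hence $\dot{\mathsf M}\le0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dynamics}]
\textbf{1.} Take smooth functions $0\le\phi_n\le1$ with uniformly bounded gradients, equal to $1$ for $|x|\le n$ and positive exactly for $|x|<n+1$. Keep the equations of the body, and replace those of the gas by
\[
\dot x_i=\phi_n(x_i)p_i,\qquad\dot p_i=\phi_n(x_i)F_i+\beta^{-1}\nabla\phi_n(x_i),
\]
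where $F_i$ is the force in \eqref{eq:system}. Only finitely many particles move. The energy of these particles and the body changes at the rate $EV^1+\beta^{-1}\sum p_i\cdot\nabla\phi_n(x_i)$, so the solution continues as long as $V$ stays bounded. Let
\[
dm=e^{-\beta U}dX\,dV\,d\mu,\qquad dm_E=e^{-\beta H}dm.
\]
Condition on the frozen particles and on the number of moving ones. The product of the vector field and the conditional density of $m_E$ has zero divergence. Therefore the cutoff flow preserves $m_E$.

\textbf{2.} We prove the estimates for the cutoff flows, uniformly in $n$. Let $\sigma$ be the first time when $|V|\ge3w$, $W\ge\delta_0w^2$ or $s=e^w$. We have $d\Prob_u\le C\,dm=Ce^{\beta H}dm_E$, and $H(X_0,V_0)\le H(X_s,V_s)+\delta_0w^2$ for $s<\sigma$. So every function $f\ge0$ of the state satisfies
\begin{equation}\label{eq:liouville}
\E_u(f_s;\ s<\sigma)\le Ce^{\beta\delta_0w^2}\int_{|V|\le3w,\ |X|\le4we^w}f\,dm.
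\end{equation}
Fix a smooth compactly supported $\phi\ge0$ with $\phi(x)=1$ for $|x|\le d+1$, and put
\[
Q_y=\sum_i\phi(x_i-y)|p_i|^2+\Big(\sum_i\phi(x_i-y)\Big)^2,\qquad y\in\Z^d.
\]
Let $f=e^{\lambda Q_y}$ with a small $\lambda>0$, or $f=e^{\beta U/2}$. The function $|\nabla\Psi|e^{-\beta\Psi/4}$ is bounded. Together with the Gaussian moments of local particle numbers and momenta, this gives $\int(f+|\dot f|)e^{-\beta U}d\mu\le C(1+|V|)$, uniformly in $X,y,n$. We use $\sup_{s<\sigma}f_s\le f_0+\int_0^\sigma|\dot f_s|\,ds$ and \eqref{eq:liouville} to get
\[
\E_u\sup_{s<\sigma}f_s\le e^{\beta\delta_0w^2+Cw}.
\]
For small $\delta_0$, Markov's inequality and a union bound show that, with probability at least $1-e^{-cw^2}$, we have $U\le\e_0w^2$ and $Q_y\le10^{-4}w^2$ for all $|y|\le2e^w$ and $s<\sigma$. This implies (a). The same argument without the body, followed by \eqref{eq:transfer}, gives (b).

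Next, $\Prob_0\le Cm_E$. Apply the same argument to $f=e^{\beta M|V|^2/4}$, stopped when $|V|$ reaches $R$. Until then $|X|\le\sqrt d+RT$, and the integral of $|\dot f|$ with respect to $m_E$ over this region is at most $e^{C(1+RT)}$. This gives \eqref{eq:Vtail}, and hence global existence for the cutoff flows. Invariance of $m_E$ gives \eqref{eq:Xtail} directly.

\textbf{3.} Fix $T$. Apply (a) with $w=\log n$, and \eqref{eq:Vtail} with $R$ a small multiple of $\log n$. By the Borel--Cantelli lemma, $\Prob_0$-almost surely and for large $n$, the flows with cutoffs $n$ and $n+1$ are $\log n$-bounded for $|x|\le n$ and $s\le T$, and $|V|+1/r$ is bounded by a power of $\log n$. Smoothing $\Psi$ where it is not used, we may count the body as one more particle, with $G_0$ a power of $\log n$. Use Lemma~\ref{lem:cone} with $\kappa=\lambda=1$ and $\varphi=n-5-|x|-c_0s$, where $c_0$ is a large power of $\log n$. It gives $d_i\le e^{-n/4}$ for every particle with a position in $\{|x|\le n/2\}$.

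Consequently all trajectories converge as $n\to\infty$, and the particles visiting a given bounded set belong to a finite set independent of $n$. The limit solves \eqref{eq:system}. The exceptional events in Step 2 are given by strict inequalities for convergent quantities, so their bounds persist by Fatou's lemma. Tameness follows from (a) and the Borel--Cantelli lemma. The same comparison, applied to two tame solutions with $n\to\infty$, gives uniqueness. The measures $\Prob_u$ are equivalent, so these statements hold for every $u$. The unperturbed flow is treated in the same way, and it preserves $\mu$ because its cutoff versions do.
\end{proof}

The constant $\e_0$ depends only on $\Psi$ and $M$, and is specified in the proof of Lemma~\ref{lem:hit}. Put
\[
v(t)=u+At,\qquad D_t=V_t-v(t)\be,\qquad\delta_1=\min\Big(\frac1{200},\frac{\delta_0}{10M}\Big).
\]
A time $t$ is \emph{$\delta$-fast} if $\sup_{s\le t}|D_s|\le\delta v(t)$.

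From now on $v$ is a large parameter, usually $v=v(t)$, and estimates are uniform in $u,t\ge0$. A quantity is \emph{negligible} if it is $O(v^{-k})$ for every $k$. We write $\tO(a)$ for a quantity bounded by $a(\log v)^C$. Let $\cG(v)$ be the event that (a) above holds for all integers $w\ge v/2$ and (b) holds for all integers $w\ge\frac12\log^2v$. Its complement has negligible probability. On $\cG(v)$ the unperturbed gas is $\log^2v$-bounded for $|x|,|s|\le v^4$.

Suppose that
\begin{equation}\label{eq:standing}
\cG(v)\text{ holds},\qquad v(s_1)\le v+1,\qquad\sup_{s\le s_1}|D_s|\le2\delta_1v.
\end{equation}
Substituting $V_s=v(s)\be+D_s$ in the definition of $W$, and using $As\le v+1$, we find $|W_s|\le8M\delta_1(v+1)^2$ on $[0,s_1]$. So (a) applies with $w=\lfloor v\rfloor$. On $[0,s_1]$ the gas is therefore $(v/100)$-bounded for $|x|\le v^4$, and in the singular case
\begin{equation}\label{eq:energy}
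\sum_{i:\,|X-x_i|\le2}|X-x_i|^{-\alpha}\le2\e_0v^2/g,\qquad r\ge cv^{-2/\alpha}.
\end{equation}

\section{Short time expansions}\label{sec:exp}

This section expresses the motion near a fast body through the unperturbed gas. The first lemma says that the wake stays behind the body.

\begin{lemma}\label{lem:front}
Assume \eqref{eq:standing}, and let $X_s^1\le a+vs/4$ on $[0,s_1]$, where $|a|\le v^3$. Compare the true and the unperturbed gas with $\lambda=v$. Then, for $s\le s_1$ and each position $x$ of $i$ with $|x|\le3v^3$,
\[
d_i(s)\le v^{-(x^1-a-vs/4-2)/4}.
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:cone} with $\varphi=\min(x^1-a-2,\ v^4-2-|x|)-vs/4$, $w=v/100$ and $\kappa=\frac14\log v$. The body exerts no force where $\varphi>-1$.
\end{proof}

Fix $t$, and let $v=v(t)$, $L=\log^5v$ and $t_-=(t-4/v)_+$. The particles that the body can meet soon after time $t$ have labels in
\[
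I=\{i:\ |\bar x_i(t)-X_t|\le3L,\ \ \bar x_i^1(t)\ge X^1_t-2\}.
\]
Their true and predicted relative positions are
\[
\zeta_i(s)=X_s-x_i(s),\qquad y_i(s)=X_t-\bar x_i(t)+(s-t)(V_t-\bar p_i(t)).
\]
The deflection due to particle $i$ is measured by $\Theta_i(s)=\int_{t_-}^s(s-s')|\nabla\Psi(\zeta_i(s'))|\,ds'$, which is nondecreasing in $s$.

\begin{lemma}\label{lem:flight}
Suppose that $\cG(v)$ holds and that $s_1\in[t,t+L/v]$ is $\delta_1$-fast.

\textup{(a)} We have $|I|=\tO(1)$, and only particles of $I$ interact with the body during $[t,s_1]$. For $i\in I$ we have $\dot\zeta_i^1\ge0.9v$ on $[t_-,s_1]$, so its interaction is confined to a time interval of length $3/v$.

\textup{(b)} For $i\in I$,
\begin{align}
|x_i(s)-\bar x_i(t)-(s-t)\bar p_i(t)|&\le\Theta_i(s)+\tO(v^{-2}),&&s\in[t_-,s_1],\label{eq:gasflight}\\
|\zeta_i(s)-y_i(s)|&\le C\sum_{j\in I}\Theta_j(s)+\tO(v^{-2}),&&s\in[t,s_1].\label{eq:flight}
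\end{align}

\textup{(c)} Let $i\in I$ and $0<b\le1$. If $|\zeta_i|\ge b$ on a subinterval of $[t_-,s_1]$, the integral of $|\nabla\Psi(\zeta_i)|$ over it is at most $Cb^{-\alpha}/v$. If the subinterval is $[t_-,s]$, then $\Theta_i(s)=\tO(b^{-\alpha}v^{-2})$. If moreover $\zeta_i^1(s)\le b$, then
\begin{equation}\label{eq:own}
\Theta_i(s)\le Cv^{-2}\big(b^{1-\alpha}+\log(2/b)\big).
\end{equation}
In the bounded case the first two bounds in \textup{(c)} need no condition on $|\zeta_i|$. The constants $C$ depend only on $\Psi$ and $M$.
\end{lemma}

\begin{proof}
Let $t_0=(t-100L/v)_+$. On $[t_0,s_1]$ we have $V^1\ge0.98v$, while nearby gas particles have speed at most $v/100$. This gives the bound on $\dot\zeta_i^1$ on the whole of this interval.

Consider the particles that visit the ball $B(X_t,10L)$ during $[t_0,s_1]$, in the true or in the unperturbed motion. At time $t_0$ they have a position in $B(X_t,12L)$. If $t_0>0$, then $X^1_{t_0}\le X_t^1-90L$. The average of $v(\cdot)$ over $[s,t_0]$ is at least $v(t_0)/2$, so $X_s^1\le X^1_{t_0}-v(t_0-s)/4$ for $s\le t_0$. Lemma~\ref{lem:front} gives $d_i(t_0)\le v^{-10}$ for all these particles. This is trivially true if $t_0=0$. Since the unperturbed gas is $\log^2v$-bounded, their number is $\tO(1)$.

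A particle that belongs to $I$, or meets the body during $[t,s_1]$, stays in $B(X_t,8L)$ in both motions. The force on it from the gas is therefore $\tO(1)$. Integrating twice gives \eqref{eq:gasflight} on $[t_0,s_1]$, with the integral in $\Theta_i$ taken from $t_0$. In particular, $x_i(s)=\bar x_i(t)+o(1)$ until the particle first meets the body. For $i\in I$ this meeting cannot occur before $t_-$, because until then $X^1\le X_t^1-3.6$. Conversely, a particle that interacts at a time $s\ge t$ first met the body at most $3/v$ earlier, and has since moved by at most $0.03$. So it belongs to $I$. This proves (a) and \eqref{eq:gasflight}. Integrating the equation of the body twice gives \eqref{eq:flight}.

For (c), take $\xi=\zeta_i^1$ as the variable of integration, and use $|\nabla\Psi(\zeta_i)|\le C\max(b,|\xi|)^{-\alpha-1}\mathbf 1_{|\xi|\le1}$, or the boundedness of $\nabla\Psi$ in the bounded case. For \eqref{eq:own}, use also $s-s'\le(b+|\xi|)/(0.9v)$.
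\end{proof}

Close encounters amplify perturbations of the trajectory. The next lemma shows that they are sparse along every path that is nearly parallel to $\be$.

\begin{lemma}\label{lem:sparse}
Let $\Psi$ be singular and $0<\delta\le\delta_1$. For each $t$, the following holds outside an event of negligible probability, where $v=v(t)$. If $s_1\in[t,t+v^{-1}\log^2v]$ is $\delta$-fast, then at most $C_0\sqrt\delta\log^2v$ particles come within distance $\delta$ of the body during $[t,s_1]$, and
\[
\int_t^{s_1}\frac{ds}{r_s}\le C_0\sqrt\delta\,\log v\cdot\frac{\log^2v}v .
\]
The constant $C_0$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:gasflight} at the first time in $[t_-,s_1]$ when $|\zeta_i|\le\delta$. It shows that, for each particle to be counted, $\bar x_i(t)$ lies within $2\delta$ of the curve $X([t_-,s_1])$. This curve has slope at most $2\delta$ with respect to $\be$.

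Tile $\R^d$ by boxes with side $\delta^{-1/2}$ along $\be$ and all other sides $\delta^{1/2}$. Their volume is at most $1$. Let $n=\lceil\sqrt\delta\log^2v\rceil$. In crossing one layer of boxes, the curve moves sideways by a bounded number of boxes. Hence its $2\delta$-neighborhood lies in a union of at most $Cn$ boxes, taken from a deterministic list of at most $v^CC^n$ unions. By \eqref{eq:poisson}, \eqref{eq:transfer} and the invariance of $\mu$, all these unions contain at most $C'n$ particles of $\omega_t$, except with negligible probability. Here $C$ and $C'$ do not depend on $\delta$.

By Lemma~\ref{lem:flight}(a) and \eqref{eq:energy}, each counted particle contributes at most $Cv^{-1}\log v$ to the integral. The times with $r_s>\delta$ contribute at most $\delta^{-1}v^{-1}\log^2v$, which is of smaller order.
\end{proof}

We will apply Lemma~\ref{lem:sparse} to consecutive \emph{windows}, which are adjacent intervals of the form $[t,t+v(t)^{-1}\log^2v(t)]$. The exceptional probabilities are summable over the windows, and their sum is negligible in terms of the initial value of $v$.

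\section{The gas ahead of the body}\label{sec:fresh}

The dynamics is deterministic, and perturbations do not have a strictly finite speed. Nevertheless, as far as Lipschitz observables are concerned, the past of a fast body gives almost no information about the gas ahead. We make this precise in Proposition~\ref{prop:fresh}.

The \emph{history} of the body is $\pi_t=(X_s,V_s,1/r_s)_{0\le s\le t}$, and histories are compared in the supremum norm. For a small constant $\eta\in(0,1)$, chosen in Lemma~\ref{lem:stability}, let
\[
\Gamma_t=\sup_{0\le s\le t}\Big[\frac v{\log v}\int_s^t\frac{ds'}{r_{s'}}-\eta v(t-s)\Big],\qquad v=v(t).
\]
In the bounded case $\Gamma_t=0$ for large $v$. Let $(\chi_y)_{y\in\Z^d}$ be a uniformly Lipschitz partition of unity, with $\chi_y$ supported in $y+[-1,1]^d$. Given $\ell$, put
\[
\Lambda_y=\{x:\ x^1\ge y^1+1+\ell,\ |x-y|\le\ell^2\}.
\]
For a function $G(\pi,\xi)$ of a history and a configuration, resampling the gas ahead of the body gives
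\[
(\Pi G)(\pi_t,\xi)=\sum_y\chi_y(X_t)\int G(\pi_t,\xi')\,\mu_{\Lambda_y}(d\xi'|\xi).
\]

\begin{proposition}\label{prop:fresh}
There is $C_2$ with the following property. Fix $q\ge0$. Let $v=v(t)$, $K\ge0$ and $8C_2(K+1)\le\ell\le\log^4v$. Let $G$ be measurable and vanish unless $t$ is $\delta_1$-fast and $\Gamma_t\le K$. Suppose that $|G|$ and its Lipschitz constant in $\pi$ are at most $v^q(1+n(\xi))^2$, where $n(\xi)$ is the number of particles of $\xi$ in $B(0,v^3)$. Then, up to a negligible term,
\[
\big|\E_uG(\pi_t,\omega_t)-\E_u(\Pi G)(\pi_t,\omega_t)\big|\le v^{q+C_2(K+1)-\ell/8}.
\]
\end{proposition}

The proof rests on a deterministic stability estimate.

\begin{lemma}\label{lem:stability}
There are $\eta$ and $C_3$ with the following property. Let $v=v(t)$, $8C_3(K+1)\le\ell\le\log^4v$ and $|h|\le v^{5/2}$. Consider two initial states in $\cG(v)$ with the same $(X_0,V_0)$, whose unperturbed configurations $\omega_t,\omega_t'$ coincide on $\{x^1<h+\ell\}$. Suppose that for the first state $t$ is $\delta_1$-fast, $X_t^1\le h$ and $\Gamma_t\le K$. Then
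\[
\|\pi_t-\pi_t'\|+|U_0-U_0'|\le v^{C_3(K+1)-1-\ell/8}.
\]
The bound on $|U_0-U_0'|$ uses, for the second state, only the part of $\cG(v)$ that concerns the unperturbed motion.
\end{lemma}

\begin{proof}
Give common labels to the particles of $\omega_t$ and $\omega_t'$ in $\{x^1<h+\ell\}$. Write $\sigma=v(t-s)$ and $\kappa=\frac14\log v$. Let $[0,s_*]\subset[0,t]$ be the maximal interval on which $|X-X'|+|V-V'|\le1$. On it both solutions satisfy \eqref{eq:standing}, and both bodies lie in $\{x^1\le h+1-\sigma/4\}$.

\textbf{1.} We first compare the solutions on a moving strip. Apply Lemma~\ref{lem:cone} backward from time $t$ to the two unperturbed motions, with $\lambda=v$ and $\varphi=\min(h+\ell-x^1,\ v^4-2-|x|)-\sigma/20$. For positions with $|x|\le3v^3$ it gives
\begin{equation}\label{eq:backward}
d_i\le v^{-(h+\ell-x^1-\sigma/20)/4}.
\end{equation}
By Lemma~\ref{lem:front}, each true motion differs from its own unperturbed motion by at most $v^{-(x^1-h-3+\sigma/4)/4}$ for $s\le s_*$. Let $a(s)=h+\ell/2-3\sigma/20$. We pass from one true motion to the other through the two unperturbed ones. This shows that the true motions satisfy
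\begin{equation}\label{eq:strip}
d_i(s)\le3v^{-(\ell/2+\sigma/10-8)/4}\le v^{3-\ell/8-\sigma/40}
\end{equation}
whenever $i$ has a position with $|x^1-a(s)|\le3$ and $|x|\le2v^3$. At $s=0$ the true and unperturbed motions agree. So at that time \eqref{eq:backward} gives \eqref{eq:strip} for all positions with $x^1\le a(0)+3$ and $|x|\le2v^3$.

\textbf{2.} Behind the strip we compare the true motions with $\lambda(s)=v/r_s$, where $r_s$ refers to the first solution. Since $\lambda\ge v$, the bound \eqref{eq:strip} remains valid. Since $|\dot r|\le3v$, we have $|\dot\lambda|/\lambda\le3\lambda$. For a large constant $C_1$, let $\eta=1/(80C_1)$ and
\[
B(s)=v^{3+C_1K-\ell/8-\sigma/80}\exp\Big(-C_1\int_s^t\lambda\Big),\qquad B(x,s)=B(s)\,e^{\kappa(|x|-v^3)_+}.
\]
The assumption $\Gamma_t\le K$ says that $\int_s^t\lambda\le(K+\eta\sigma)\log v$. Hence
\begin{equation}\label{eq:B}
v^{3-\ell/8-\sigma/40}\le B(s)\le v^{3+C_1K-\ell/8}.
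\end{equation}
Since $\sigma\le v^2/A$, we have $B(x,s)>1$ for $|x|\ge2v^3$. For large $C_3$ we also have $B(s)\le r_s/20$, by \eqref{eq:energy}.

Let $d_X=|X-X'|+|V-V'|/\lambda$. Let $\mathsf M(s)$ be the maximum of $1$, of $d_X/B(s)$, and of the ratios $d_i/B(x,s)$ over all positions with $x^1\le a(s)+3$. By Step 1, $\mathsf M(0)=1$ and the ratios in the strip never exceed $1$. In particular, $\mathsf M$ is Lipschitz.

Suppose that $1<\mathsf M\le2$. Every particle that interacts with the body in either motion has $d_j\le\mathsf MB(s)\le r/10$. Apply the mean value theorem and \eqref{eq:energy}, or the bound on the number of particles in the bounded case. We get
\[
\sum_j|\nabla\Psi(X-x_j)-\nabla\Psi(X'-x_j')|\le Cv^2r^{-2}\,\mathsf MB(s)=C\lambda^2\mathsf MB(s).
\]
A maximizing gas particle lies behind the strip, so in \eqref{eq:local} we have $d_j\le e^{2\kappa}d_i$. Moreover $8G_0(v/100)e^{2\kappa}/\lambda\le\lambda$. Thus the maximizing distance, $d_i$ or $d_X$, has logarithmic derivative at most $C\lambda$, where $C$ does not depend on $C_1$. Along the corresponding trajectory, the logarithmic derivative of $B(x,s)$ is at least $C_1\lambda+\kappa v/20-\kappa v/100$. Taking $C_1\ge C$, we obtain $\dot{\mathsf M}\le0$ almost everywhere. Therefore $\mathsf M\equiv1$ on $[0,s_*]$.

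\textbf{3.} It follows that the differences of $X$, $V$, $1/r$ and $U$ are at most $Cv^2r^{-2}B(s)$. By \eqref{eq:energy} and \eqref{eq:B}, this gives the asserted bound on $[0,s_*]$ if $C_3$ is large. Hence $s_*=t$. At time $0$ we used only \eqref{eq:backward} and the bounds on the first solution.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fresh}]
Only $O(v^{2d})$ values of $y$ contribute, so it suffices to treat one term $G_y=\chi_y(X_t)G$ with the kernel $\mu_{\Lambda_y}$. Let $h=y^1+1$. Let $\mathcal K$ be the set of histories for which $t$ is $\delta_1$-fast, $X^1_t\le h$ and $\Gamma_t\le K$. Then $G_y$ vanishes outside $\mathcal K$.

Sample $(X_0,V_0,\omega)$ from $\Prob_u^*$, sample $\omega_t'$ from $\mu_{\Lambda_y}(\cdot|\omega_t)$, and obtain $\omega'$ by running the unperturbed flow backward. Since this flow preserves $\mu$, the joint law is invariant under the exchange of $\omega$ and $\omega'$. Denote expectation for it by $\E^*$. Let $f,f'$ be the values of $d\Prob_u/d\Prob^*_u$ at the two initial states. The difference to be estimated is
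\begin{equation}\label{eq:exchange}
\E^*\big[f'G_y(\pi_t',\omega_t')-fG_y(\pi_t,\omega_t')\big].
\end{equation}

Suppose that both states are in $\cG(v)$. Then either both terms vanish, or Lemma~\ref{lem:stability} applies with one of the two states as the first. Since $f'/f=e^{\beta(U_0-U_0')}$, the integrand is at most
$Cv^{q+C_3(K+1)-\ell/8}(f+f')(1+n(\omega_t'))^2$ in absolute value.

For the remaining event $\mathcal B$, we claim that $\E^*(f;\ \pi_t\in\mathcal K,\ \mathcal B)$ is negligible. The part where the first state is not in $\cG(v)$ is at most $\Prob_u(\cG(v)^c)$. The part where the second state violates the unperturbed bounds is negligible by the Cauchy--Schwarz inequality, since the proof of Proposition~\ref{prop:dynamics}(b) gives those bounds under $\mu$. On the rest, the last assertion of Lemma~\ref{lem:stability} gives $f\le2f'$, so the contribution is at most $2\Prob_u(\cG(v)^c)$. This proves the claim. By symmetry it also holds with $f',\pi_t'$ in place of $f,\pi_t$.

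Finally, $\E^*[(f+f')(1+n(\omega'_t))^4]\le v^C$. Another use of the Cauchy--Schwarz inequality bounds \eqref{eq:exchange} as required, if $C_2$ is large.
\end{proof}

\section{Weak singularities}\label{sec:weak}

In this section the assumptions of Theorem~\ref{thm:main}(a) hold and $u$ is large. We introduce a time $\tau$ at which the motion ceases to be almost free, and show that it is infinite with high probability.

Uniqueness of the Gibbs measure enters in the following way. The density of $\mu_\Lambda(\cdot|\xi)$ at a point $x\in\Lambda$ is
\[
\varrho_\Lambda(x|\xi)=z\int e^{-\beta\sum_j\Phi(x-x_j)}\,d\mu_\Lambda(\cdot|\xi).
\]
Let $\varrho$ be the density of $\mu$. Let $\mathfrak m(R)$ be the supremum of $|\varrho_\Lambda(x|\xi)-\varrho|$ over all $x$, $\xi$ and bounded $\Lambda\supset B(x,R)$. Then $\mathfrak m(R)\to0$ as $R\to\infty$. Indeed, we may take $x=0$. On a fixed bounded set $B\subset\Lambda$, the kernels have densities at most $e^{z|B|}$ with respect to the Poisson process. So any sequence of kernels with $R\to\infty$ has a subsequence that converges on all bounded local functions. The limit is a Gibbs measure because $\Phi$ has finite range, and hence it is $\mu$.

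Choose a $C^1$ function $\Delta$ with $\Delta(0)=0$, whose derivative is positive, decreases to zero, and satisfies
\[
\Delta'(v)\ge1/\log v+\mathfrak m(\log^2v)^{1/2}\quad\text{for large }v.
\]
Then $v/\log v\le\Delta(v)=o(v)$. Since $d\ge3$ and $\alpha<d-1$, we can fix $\gamma$ and $\e>0$ such that
\[
\frac2{d-1}<\gamma<2,\qquad\e<\min\big(\tfrac12,\gamma,2-\alpha\gamma\big),\qquad\alpha\e<\min(1,2-\gamma).
\]
Let $\vartheta$ be uniform on $[1,2]$ and independent of the initial state. Define
\[
R_t=\sup_{s\le t}\max\Big(\frac{|D_s|}{\Delta(v(s))},\ \frac{v(s)^{-\gamma}}{r_s},\ \frac{\Gamma_s}{2\log^2v(s)}\Big),\qquad\tau=\inf\{t:R_t\ge\vartheta\}.
\]

\begin{proposition}\label{prop:weak}
There is $c>0$ such that $\Prob_u(\tau<\infty)\le u^{-c}$ for all large $u$.
\end{proposition}

The threshold is random in order to make survival a Lipschitz observable. Given the initial state, the probability of $\{\tau>t\}$ is $\psi(R_t)$, where
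\[
\psi(x)=\min(1,(2-x)_+).
\]
This is a function of $\pi_t$ with Lipschitz constant at most $v^3$. It vanishes unless $t$ is $\delta_1$-fast and $\Gamma_t\le4\log^2v$. We take $\ell=\log^3v$ in this section, so the error in Proposition~\ref{prop:fresh} is negligible.

If $\tau>0$ and Lemma~\ref{lem:flight} is used with $s_1\le\tau$, then $r\ge b_*:=v^{-\gamma}/3$ on $[t_-,s_1]$. Hence
\begin{equation}\label{eq:crude}
|\zeta_i(s)-y_i(s)|+\frac{|D_s-D_t|}{\Delta(v)}=\tO(v^{\alpha\gamma-2})=o(v^{-\e}),\qquad i\in I,\ s\in[t,s_1].
\end{equation}

\subsection{The initial stretch}

\begin{lemma}\label{lem:start}
Let $t_1=u^{-1}\log^4u$. With probability at least $1-u^{-c}$, we have $\tau>t_1$, $|D_{t_1}|\le\Delta(u)/2$, and $\Gamma_t\le\log^2v(t)$ for all finite $t\le\tau$.
\end{lemma}

\begin{proof}
The last assertion is trivial in the bounded case. In the singular case, fix $\delta\le\delta_1$ with $5C_0\sqrt\delta\le\eta$. All times $0<t\le\tau$ are $\delta$-fast if $u$ is large. Apply Lemma~\ref{lem:sparse} to all the windows, starting from time $0$. Adjacent windows have comparable lengths, so those that meet $[s,t]$ have total length at most $5(t-s)+5v(t)^{-1}\log^2v(t)$. Summing over them gives $\Gamma_t\le\log^2v(t)$.

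By \eqref{eq:poisson} and the Cauchy--Schwarz inequality, with probability at least $1-u^{-c}$ we have $|D_0|\le\sqrt u$, and no particle starts within $3u^{-\e}$ of the segment $\{X_0+sV_0:0\le s\le t_1\}$. For $s\le t_1$, and as long as $r\ge u^{-\e}$ and $|D|\le\sqrt u+1$, Lemma~\ref{lem:flight} gives $r_s\ge2u^{-\e}$ and $|D_s-D_0|=\tO(u^{\alpha\e-1})=o(1)$. By continuity these bounds hold on $[0,t_1]$. Hence $\tau>t_1$.
\end{proof}

\subsection{Close encounters}

\begin{lemma}\label{lem:close}
Let $\Psi$ be singular, $t\ge t_1$ and $v=v(t)$. Let $\rho$ be the minimum of $r$ on $[t,t+1/v]\cap[0,\tau]$, with $\rho=1$ if this set is empty. Then
\[
\Prob_u(\rho\le b)=\tO(b^{d-1})\qquad\text{uniformly in }b_*\le b<1.
\]
\end{lemma}

The difficulty is that the prediction error \eqref{eq:crude} can be much larger than $b$. We will see that it is so large only after another close encounter, whose small probability makes up for the loss.

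\begin{proof}
We work on $\cG(v/2)\cap\{\tau\ge t\}$ and put $s_0=\min(\tau,t+1/v)$. Let $k_0$ be a large constant. Consider the $k_0$ times $t'=t-3k\ell/v$, $1\le k\le k_0$. They are positive since $t\ge t_1$. For such a $t'$, form the predictions $y_i$ at time $t'$. For each particle with $|\bar p_i(t')|\le\log^2v$, put
\[
a_i=\min\{|y_i(s)|:\ t'+2\ell/v\le s\le t+1/v\}.
\]

\noindent\textbf{Claim 1.} For $v^{-2}\le a,a'\le2$,
\begin{align*}
\Prob_u(\tau>t',\ a_i\le a\text{ for some }i)&=\tO(a^{d-1}),\\
\Prob_u(\tau>t',\ a_i\le a\text{ and }a_j\le a'\text{ for some }i\ne j)&=\tO((aa')^{d-1}).
\end{align*}
\emph{Proof of the claim.} Apply Proposition~\ref{prop:fresh} at time $t'$ to
\[
\psi(R_{t'})\sum_i\psi(a_i/a)\qquad\text{and}\qquad\psi(R_{t'})\sum_{i\ne j}\psi(a_i/a)\psi(a_j/a').
\]
Every contributing particle lies in $\Lambda_y$ whenever $\chi_y(X_{t'})>0$. For a given momentum, the condition $a_i\le2a$ confines its position to a tube of volume $\tO(a^{d-1})$. The bound $z^k$ on the correlation functions finishes the proof. \hfill$\square$

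\smallskip
\noindent\textbf{Claim 2.} If $k_0$ is large then, except with probability $O(v^{-2d})$, one of the times $t'$ has $r>v^{-\e}$ on $[t'-5/v,\ t'+2\ell/v]$.

\noindent\emph{Proof of the claim.} Use \eqref{eq:crude} from the time $t''=t-3(k_0+1)\ell/v$. If particle $i$ comes within $v^{-\e}$ of the body during $[t'',s_0]$, then $\bar x_i(t'')$ lies within $2v^{-\e}$ of the predicted path of the body. This path is a segment in $B(0,v^3)$ of length at most $\log^4v$. It is within $v^{-\e}$ of one of $O(v^{8d})$ segments with endpoints in $v^{-1}\Z^d$. By \eqref{eq:poisson}, the $\mu$-probability that one of these segments has $k_0$ particles within distance $3v^{-\e}$ is $\tO(v^{8d-\e(d-1)k_0})$. For large $k_0$ this is at most $v^{-4d}$, and we apply \eqref{eq:transfer}. Otherwise fewer than $k_0$ particles come that close. By Lemma~\ref{lem:flight}(a), each does so in at most one of the $k_0$ intervals. \hfill$\square$

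\smallskip
If $b\ge v^{-\e}$, then by \eqref{eq:crude} the event $\rho\le b$ implies $a_i\le2b$ for some $i$, and Claim 1 applies. Now let $\rho\le b<v^{-\e}$, and use Lemma~\ref{lem:flight} from a time $t'$ given by Claim 2. Put $\theta(x)=x^{-\alpha}v^{-2}$, so that $\theta(b_*)=o(v^{-\e})$.

Choose successively $(i_k,s_k)$ to minimize $|\zeta_i(s)|$ over $i\in I\setminus\{i_1,\dots,i_{k-1}\}$ and $s\in[t'_-,s_{k-1}]$. Let $b_k$ be the minimum, truncated at $1$, with $b_k=1$ if no particle is left. Then $b_*\le b_1\le b$ and $b_1\le b_2\le\cdots$.

Suppose that $b_k\le v^{-\e}$. Then $s_k\ge t'+2\ell/v$ by the choice of $t'$. For $j\le k$, formula \eqref{eq:own} gives $\Theta_{i_j}(s_k)\le\Theta_{i_j}(s_j)=\tO(b_j)$, because $\theta(b_j)\le1$ and $b_j\ge v^{-2}$. All other particles stay at distance at least $b_{k+1}$ up to time $s_k$. So \eqref{eq:flight} yields
\begin{equation}\label{eq:chain}
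a_{i_k}=\tO\big(b_k+\theta(b_{k+1})\big).
\end{equation}
Let $k$ be the first index with $\theta(b_{k+1})\le b_k$. Since $\theta(v^{-\e})\le b_*$, this index exists and $b_k\le v^{-\e}$. If $k=1$, then $a_{i_1}=\tO(b)$. If $k\ge2$, then \eqref{eq:chain} gives
\[
a_{i_k}=\tO(b_k),\qquad a_{i_{k-1}}=\tO(\theta(b_k)).
\]
Since $x\theta(x)$ is monotone, we also have $b_k\theta(b_k)\le\max(v^{-2},b_1\theta(b_1))\le b$. Apply Claim 1, summing over the times $t'$ and over the $O(\log v)$ dyadic ranges of $b_k$. Both cases have probability $\tO(b^{d-1})$. The exceptional probability in Claim 2 is smaller than $b_*^{d-1}$.
\end{proof}

\subsection{Averaging of the force}

Put $f(t)=\big(|D_t|/\Delta(v(t))-\frac12\big)_+^2$.

\begin{lemma}\label{lem:average}
There is $c>0$ such that, for all $T\ge t_1$,
\[
\E_u\big[f((T+1)\wedge\tau)-f(T\wedge\tau)\big]\le v(T)^{-1-c}.
\]
\end{lemma}

\begin{proof}
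Let $v=v(T)$. The increment is at most $9/4$ in absolute value, so we may estimate it on $\cG(v/2)$. Let $\Xi_t$ be the gradient of $(|\cdot|-\frac12)_+^2$ at $D_t/\Delta(v(t))$. Then $|\Xi_t|\le3$ before $\tau$, and
\begin{equation}\label{eq:fdot}
\dot f(t)\le\frac{\Xi_t\cdot\dot D_t-\frac12A\Delta'(v(t))|\Xi_t|}{\Delta(v(t))},\qquad\dot D_t=-\frac1M\sum_i\nabla\Psi(X_t-x_i(t)).
\end{equation}
Let $\e'=\e/(2\alpha+4)$. In the singular case, use a smooth cutoff to write $\Psi=\Psi_{\rm reg}+\Psi_{\rm sing}$, where $\Psi_{\rm sing}$ is supported in $\{|x|\le v^{-\e'}\}$, $|\nabla\Psi_{\rm sing}|\le C|\nabla\Psi|$, and
\[
\|\Psi_{\rm reg}\|_{C^2}\le Cv^{\e/2},\qquad\|\nabla\Psi_{\rm reg}\|_{L^1}\le C.
\]
In the bounded case take $\Psi_{\rm reg}=\Psi$.

\textbf{1.} Cover $[T,T+1]$ by $O(v)$ intervals of the kind used in Lemma~\ref{lem:close}. By Lemma~\ref{lem:flight}, the integral of $\sum_i|\nabla\Psi_{\rm sing}(X-x_i)|$ over the part of one of them before $\tau$ is $\tO(\rho^{-\alpha}/v)\mathbf 1_{\rho\le v^{-\e'}}$. A dyadic sum and Lemma~\ref{lem:close} give
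\[
\E_u(\rho^{-\alpha};\ \rho\le v^{-\e'})=\tO(v^{-\e'(d-1-\alpha)}).
\]
So $\Psi_{\rm sing}$ contributes $\tO(v^{-1-\e'(d-1-\alpha)})$ to the expected increment.

\textbf{2.} For $t\in[T,T+1]$, let $t'=t-2\ell/v$ and
\[
\widehat F_t=-\frac1M\sum_i\nabla\Psi_{\rm reg}\big(X_{t'}+(t-t')V_{t'}-\bar x_i(t')\big).
\]
If $t'<\tau$, then $\widehat F_t=\tO(v^{\e/2})$. If $t<\tau$, then \eqref{eq:crude} and the bound $(t-t')\bar p_i(t')=\tO(1/v)$ show that the regular part of $\dot D_t$ equals $\widehat F_t+\tO(v^{-\e/2})$. They also give $|\Xi_t-\Xi_{t'}|\le v^{-\e}$. The set of $t$ with $t'<\tau\le t$ has measure at most $2\ell/v$. Hence, up to an error $\tO(v^{-1-\e/2})$, the remaining part of the bound \eqref{eq:fdot} integrates to
\begin{equation}\label{eq:mainterm}
\int_T^{T+1}\mathbf 1_{\tau>t'}\,\frac{\Xi_{t'}\cdot\widehat F_t-\frac12A\Delta'(v(t))|\Xi_{t'}|}{\Delta(v(t))}\,dt.
\end{equation}
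This variable has a polynomially bounded second moment. So we may take its expectation without the restriction to $\cG(v/2)$, at a negligible cost.

\textbf{3.} Apply Proposition~\ref{prop:fresh} at time $t'$ to $G=\psi(R_{t'})\,\Xi_{t'}\cdot\widehat F_t$. When $\psi(R_{t'})\chi_y(X_{t'})>0$, the unit ball around $X_{t'}+(t-t')V_{t'}$ is at distance at least $\ell/2$ from the complement of $\Lambda_y$. Since $\int\nabla\Psi_{\rm reg}=0$, the constant density $\varrho$ contributes nothing to the mean force. Therefore
\[
|\Pi G|\le C\mathfrak m(\ell/2)\,\psi(R_{t'})|\Xi_{t'}|\le\tfrac12A\Delta'(v(t))\,\psi(R_{t'})|\Xi_{t'}|.
\]
Thus the expectation of \eqref{eq:mainterm} is bounded above by a negligible quantity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
On the event of Lemma~\ref{lem:start}, a finite $\tau$ requires $r_\tau\le v(\tau)^{-\gamma}$ or $f(\tau)\ge1/4$. The first possibility occurs only in the singular case. By Lemma~\ref{lem:close}, its probability is at most
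\[
C\int_u^\infty v^{1-\gamma(d-1)}(\log v)^C\,dv\le u^{-c},
\]
since $\gamma(d-1)>2$. For the second, sum Lemma~\ref{lem:average} over $T=t_1,t_1+1,\dots$. The increments vanish if $\tau\le t_1$, and $\E_u(f(t_1);\tau>t_1)\le\frac94u^{-c}$ by Lemma~\ref{lem:start}. Fatou's lemma gives $\E_u(f(\tau);\ t_1<\tau<\infty)\le Cu^{-c}$, and Markov's inequality completes the proof.
\end{proof}

\section{Strong singularities}\label{sec:strong}

In this section $\alpha\ge d-1\ge2$ and $u=0$, so $v=v(t)=At$. Uniqueness of the Gibbs measure is not assumed. For $0<\delta\le\delta_1$ and an integer $N\ge1$, we now put
\[
R_t=\sup_{s\le t}\frac{|D_s|}{\delta v(s)/3+N}.
\]
If $R_t\le2$ and $t$ is large, then $t$ is $\delta$-fast.

\begin{proposition}\label{prop:strong}
There is $\delta>0$ such that $\Prob_0(R_t\le1\text{ for all }t)=0$ for every $N$.
\end{proposition}

Fix a large constant $\ell$ such that the error in Proposition~\ref{prop:fresh}, with $K=1$ and $q=11$, is at most $v^{-5}$ for large $v$. It does not depend on $\delta$ or $N$. Keeping $\ell$ bounded avoids logarithmic losses, which matters when $\alpha=d-1$.

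Let $b=v^{-2/\alpha}$. To a state $Z=(X,V)$ of the body we attach the segment $\{X+\sigma V/v:0\le\sigma\le4\ell\}$. A pair $(Z,\xi)$ is \emph{clear} if all particles of $\xi$ are at distance more than $\delta/2$ from this segment. It is \emph{aimed} if the same holds for all particles but one, called the target, and the target $(x,p)$ satisfies
\begin{equation}\label{eq:aim}
|p|\le1,\qquad|X-x+\sigma(V-p)/v|<b\quad\text{for some }\sigma\in[2\ell,3\ell].
\end{equation}
Let $S_\xi$ be the set of $Z$ for which $(Z,\xi)$ is aimed. With $\psi$ as in Section~\ref{sec:weak} and $Z_t=(X_t,V_t)$, define
\[
w_t=\psi(R_t)\,\psi(1+\Gamma_t)\,\psi\Big(\max_{[t-4/v,\,t]}\frac\delta r\Big),\qquad G_t(\pi_t,\xi)=w_t\big(1-v^{10}\operatorname{dist}(Z_t,S_\xi)\big)_+ .
\]
The function $G_t$ satisfies the assumptions of Proposition~\ref{prop:fresh} with $K=1$ and $q=11$. The next two lemmas say that an aimed configuration ends the almost free motion, and that clear configurations are frequent.

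\begin{lemma}\label{lem:hit}
For large $t$, if $\cG(v)$ holds and $G_t(\pi_t,\omega_t)>0$, then $R_t<2<R_{t+4\ell/v}$.
\end{lemma}

\begin{proof}
The first inequality follows from $w_t>0$. Suppose that the second fails. Then Lemma~\ref{lem:flight} applies with $s_1=t+4\ell/v$. The pair $(Z_t,\omega_t)$ is aimed, with $\delta/4$ and $2b$ in place of $\delta/2$ and $b$. Let $j$ be the target. Then $|y_j(s_*)|\le2b$ at some time $s_*$, and $-3.1\ell\le\zeta_j^1(t)<0$. So $\zeta_j^1$ vanishes at a time $s_2\in(t,s_1)$.

Let $\rho=\min(1,\min_{[t_-,s_2]}|\zeta_j|)$. By \eqref{eq:energy},
\begin{equation}\label{eq:rho}
\rho^{-\alpha}\le2\e_0v^2/g.
\end{equation}
By \eqref{eq:own}, $\Theta_j(s_2)\le C\rho^{1-\alpha}v^{-2}+\tO(v^{-2})$. In view of \eqref{eq:rho}, this is $o(1)$, and it is also at most $C\e_0\rho+\tO(v^{-2})$.

The other particles of $I$ have $|\zeta_i|\ge\delta/2$ on $[t_-,t]$ and $|y_i|\ge\delta/4-o(1)$ on $[t,s_1]$. By \eqref{eq:flight} and continuity, they have $|\zeta_i|\ge\delta/8$ up to time $s_2$, and so $\Theta_i(s_2)=\tO(v^{-2})$. Consequently
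\[
\mathcal E:=|\zeta_j(s_2)-y_j(s_2)|\le C\e_0\rho+\tO(v^{-2}).
\]
We have $|y_j^1(s_2)|\le\mathcal E$, and the constant vector $\dot y_j$ satisfies $|\dot y_j|\le2\dot y_j^1$. Hence $|y_j(s_2)|\le2b+2(\mathcal E+2b)$, and
\[
\rho\le|\zeta_j(s_2)|\le6b+3C\e_0\rho+\tO(v^{-2}).
\]
Here $C$ depends only on $\Psi$ and $M$, and $\tO(v^{-2})=o(b)$ because $\alpha>1$. We choose $\e_0$ so that $3C\e_0\le1/2$ and $2\e_0/g<13^{-\alpha}$. Then $\rho\le13v^{-2/\alpha}$, which contradicts \eqref{eq:rho}.
\end{proof}

\begin{lemma}\label{lem:clear}
If $\delta$ is small enough, the following holds almost surely on $\{R_t\le1\text{ for all }t\}$. For all large $T$, the set of $t\in[T,2T]$ such that $w_t=1$ and $(Z_t,\omega_t)$ is clear has measure at least $T/2$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, $\cG(v)$ holds for all large $v$, and the conclusion of Lemma~\ref{lem:sparse} holds in all late windows. Thus, for large $T$,
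\[
\int_0^{2T}\frac{ds}{r_s}\le C\sqrt\delta\,T\log T.
\]
If $\Gamma_t>0$, then the average of $1/r$ over some interval $[s,t]$ exceeds $\eta\log v(t)$. By the Hardy--Littlewood maximal inequality, such $t\in[T,2T]$ have measure at most $C\sqrt\delta\,T/\eta$.

By Lemmas~\ref{lem:sparse} and \ref{lem:flight}(a), the times in $[T/2,3T]$ with $r\le\delta$ are covered by $C\sqrt\delta\,v(T)T$ intervals of length $C/v(T)$. So, apart from a set of measure $C\sqrt\delta\,\ell T$, each $t\in[T,2T]$ has $r>\delta$ on $[t-4/v,t+4\ell/v]$. For such $t$ the pair $(Z_t,\omega_t)$ is clear. Indeed, a particle of $\omega_t$ within $\delta/2$ of the segment would belong to $I$, and by \eqref{eq:flight} it would come within $\delta/2+o(1)$ of the body. It remains to choose $\delta$ with $C\sqrt\delta(\eta^{-1}+\ell)\le1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strong}]
Take $\delta$ from Lemma~\ref{lem:clear}, and let $T_0$ be large. Since $R_t$ is nondecreasing, the set of $t\ge T_0$ with $R_t<2<R_{t+4\ell/v(t)}$ has measure at most $8\ell$ with respect to $v(t)\,dt$. So Lemma~\ref{lem:hit} gives
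\begin{equation}\label{eq:finite}
\int_{T_0}^\infty v(t)\,\E_0G_t(\pi_t,\omega_t)\,dt<\infty.
\end{equation}

Suppose that $w_t>0$, that $(Z_t,\xi)$ is clear, and that $\chi_y(X_t)>0$. For each $|p|\le1$, the positions $x$ satisfying \eqref{eq:aim} form a tube of volume at least $cb^{d-1}$. This tube lies in $\Lambda_y$, at distance more than $1$ from its complement. If the resampled configuration in $\Lambda_y$ consists of one such particle and nothing else, the new pair is aimed. That particle has no interaction energy, and the partition function is at most the constant $e^{z|\Lambda_y|}$. Therefore
\[
\Pi G_t\ge c\,b^{d-1}\,w_t\,\mathbf 1_{(Z_t,\xi)\text{ is clear}}.
\]
Since $\alpha\ge d-1$, we have $b^{d-1}\ge v^{-2}$. Proposition~\ref{prop:fresh} and \eqref{eq:finite} now yield
\[
\E_0\int_{T_0}^\infty w_t\,\mathbf 1_{(Z_t,\omega_t)\text{ is clear}}\,\frac{dt}t<\infty.
\]
By Lemma~\ref{lem:clear}, the integral is almost surely infinite on $\{R_t\le1\text{ for all }t\}$. So this event has probability zero.
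\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) On $\{\tau=\infty\}$ we have $|V_t-(u+At)\be|\le2\Delta(u+At)=o(t)$, so the body runs away. The first assertion thus follows from Proposition~\ref{prop:weak}. Since $\Prob_0$ and $\Prob_u$ are equivalent, the body runs away with $\Prob_0$-probability $p_0>0$. On this event $X_t^1/t^2\to A/2$, and Fatou's lemma gives
\[
\liminf_{t\to\infty}t^{-2}\,\E_0(X_t^1)_+\ge Ap_0/2.
\]
For the negative part, \eqref{eq:Vtail} and \eqref{eq:Xtail} give
\[
\E_0(X_t^1)_-\le t+t^3\,\Prob_0(X_t^1<-t,\ |X_t|<t^3)+\E_0(|X_t|;\ |X_t|\ge t^3)=t+o(1).
\]
This proves the assertion about the mean displacement.

(b) Take $\delta$ from Proposition~\ref{prop:strong}. If $\limsup_{t\to\infty}|V_t/t-A\be|<\delta A/3$, then there is an integer $N$ such that $|V_t-At\be|\le\delta At/3+N$ for all $t$. By Proposition~\ref{prop:strong} this has $\Prob_0$-probability zero, and hence $\Prob_u$-probability zero for every $u$.
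\end{proof}

\end{document}
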